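\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[nottoc]{tocbibind}
\usepackage{hyperref}
\allowdisplaybreaks[1]

\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^{n+k}}
\newcommand{\Hn}{\mathscr{H}^{n}}
\newcommand{\Gr}{\mathbf{G}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\rect}{\mathrm{rect}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\newtheorem{mthm}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{seclem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
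\numberwithin{equation}{section}

\begin{document}

\title{Purely unrectifiable sets disappear\\ under mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a compact subset of Euclidean space move by $n$-dimensional level set flow, in any co-dimension. We show that a relatively open part which is purely unrectifiable and has $\sigma$-finite $n$-dimensional measure does not affect the flow at any positive time. For sets of $\sigma$-finite measure, the extinction time is bounded in terms of the rectifiable part alone. We also show that the initial measure of an integral Brakke flow is always integer rectifiable. In co-dimension one we bound the extinction time of an arbitrary compact set by its Lipschitz harmonic capacity. The main tools are Huisken's backward heat kernel and Preiss' density theorem.
\end{abstract}

\tableofcontents

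\section{Introduction}

\subsection{Overview}

\paragraph{Setting}
Fix integers $n,k\geq 1$. Let $\Gr$ be the set of $n$-dimensional linear subspaces of $\RN$, each identified with the orthogonal projection onto it. Given a non-empty compact set $K\subset\RN$, let $u$ be the uniformly continuous viscosity solution of
\begin{align}
\label{lsf}
\partial_tu=\min\left\{S\cdot D^2u:\;S\in\Gr,\;S\,Du=0\right\}
\end{align}
with $u(0,\cdot)=\dist(\cdot,K)$. The \emph{level set flow} and the \emph{extinction time} of $K$ are
\begin{align*}
F_t(K):=\{x:\;u(t,x)=0\},
\qquad
T(K):=\sup\{t\geq 0:\;F_t(K)\neq\emptyset\}.
\end{align*}
We put $F_t(\emptyset):=\emptyset$ and $T(\emptyset):=0$. If $K$ is a smooth closed $n$-dimensional submanifold, then $F_t(K)$ is its mean curvature flow for as long as that flow is smooth and embedded.

A Borel set is \emph{rectifiable} if $\Hn$-almost all of it can be covered by countably many Lipschitz images of $\R^n$. It is \emph{purely unrectifiable} if it meets every such image in an $\Hn$-null set. A Borel set $E$ of $\sigma$-finite $\Hn$-measure is the disjoint union of a rectifiable set $E^{\rect}$ and a purely unrectifiable set. This splitting is unique up to null sets.

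\paragraph{Problem 1}
Let $K'\subset K$ be compact. We call $K\setminus K'$ \emph{removable} if $F_t(K)=F_t(K')$ for all $t>0$. For $K'=\emptyset$ this says that $K$ disappears instantly. For $k=1$ Evans and Spruck \cite{es3} proved
\begin{align}
\label{esbound}
T(K)\leq C\,\Hn(K)^{2/n},
\end{align}
so null sets disappear instantly. What happens to sets of positive measure? Are purely unrectifiable sets of finite measure removable? Can the measure in \eqref{esbound} be replaced by a capacity?

\paragraph{Problem 2}
Let $(\mu_t)_{t\in(0,\tau)}$ be an integral Brakke flow, for instance a smooth mean curvature flow. Assume that $\mu_t$ converges to a Radon measure $\mu$ as $t\searrow 0$. Does $\mu$ have to be rectifiable, and does it have integer multiplicity?

\medskip
Both problems concern one prescribed time. At almost every time a Brakke flow has square integrable mean curvature, and Allard's rectifiability and compactness theorems \cite{allard} apply. As $t\searrow 0$, however, the first variation may become unbounded, and a weak limit of smooth submanifolds of bounded area can be any finite measure. To our knowledge neither problem has been answered before. We do not know of a source which states them as conjectures.

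\paragraph{History and known results}
The level set flow is due to Evans and Spruck \cite{es1} and Chen, Giga and Goto \cite{cgg} for $k=1$, and to Ambrosio and Soner \cite{as96} in general. Evans and Spruck showed that a proper compact subset of a smooth closed connected hypersurface disappears instantly \cite[\S 8]{es1}. Lauer \cite{lauer} proved the same for locally connected continua in the plane which have zero area and connected complement. On the other hand there are fractal sets which are smoothed by the flow, see \cite{lauer} and Hershkovits \cite{her1}.

Hershkovits \cite{her2} derived a bound like \eqref{esbound} from Huisken's monotonicity formula \cite{huisken}, for flows of integral cycles in any co-dimension. Recently Choi, Du, Park and Youn \cite{cdpy} found the optimal constant in \eqref{esbound} for boundaries of smooth or Lipschitz domains. These bounds involve the full initial area, so they do not separate rectifiable from unrectifiable sets.

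Problem 1 has a classical elliptic counterpart. A compact planar set of finite length is removable for bounded analytic functions if and only if it is purely unrectifiable. This was Vitushkin's conjecture, whose proof was completed by David \cite{david}. Nazarov, Tolsa and Volberg \cite{ntv} proved the corresponding theorem for Lipschitz harmonic functions in $\R^{n+1}$. Tolsa \cite{tolsa} gave a geometric description of the associated capacity.

As for Problem 2, the existence theorems of Ilmanen \cite{ilmanen} and of Kim and Tonegawa \cite{kt} start from rectifiable data. Daniels-Holgate \cite{dh} constructs integral Brakke flows from much rougher sets, which are attained in Hausdorff distance and not as measures. Rectifiability theorems for measure valued flows, such as those of Ambrosio and Soner \cite{as97} and Bethuel, Orlandi and Smets \cite{bos}, hold at almost every time. For rectifiability in space-time see Liu and Workman \cite{lw}.

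\paragraph{Results of the present article}
The analogue of David's theorem holds for mean curvature flow in every dimension and co-dimension.

\begin{mthm}
\label{main1}
Let $K'\subset K\subset\RN$ be compact. If $K\setminus K'$ is purely unrectifiable and has $\sigma$-finite $\Hn$-measure, then
\begin{align*}
F_t(K)=F_t(K')\qquad\text{for all }t>0.
\end{align*}
Moreover every compact set $K$ of $\sigma$-finite $\Hn$-measure satisfies
\begin{align}
\label{main1b}
T(K)\leq\frac{1}{4\pi e}\,\Hn\left(K^{\rect}\right)^{2/n}.
\end{align}
A pointwise version is given in Theorem \ref{clearthm}.
\end{mthm}

\begin{remark}
\begin{enumerate}
\item If $K$ has $\sigma$-finite measure, it thus has the same flow as the support of $\Hn\res K^{\rect}$. For $n\geq 2$ the discarded part can be connected, see Example \ref{sponge}.
\item The $\sigma$-finiteness cannot be dropped. The von Koch snowflake is purely unrectifiable for $n=1$, but it encloses a disc and so survives for a positive time.
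\item For a round $n$-sphere the two sides of \eqref{main1b} differ by the factor $\lambda_n^{2/n}$, where $\lambda_n=\Hn(\mathbb{S}^n)(n/(2\pi e))^{n/2}<1.53$. So the constant is asymptotically optimal as $n\to\infty$. We do not determine the best constant for fixed $n$.
\end{enumerate}
\end{remark}

The answer to Problem 2 is positive as well.

\begin{mthm}
\label{main2}
Let $U\subset\RN$ be open and let $(\mu_t)_{t\in(0,\tau)}$ be an $n$-dimensional integral Brakke flow in $U$. Suppose that $\mu_t\to\mu$ as $t\searrow 0$, for a Radon measure $\mu$ on $U$. Then $\mu=\theta\,\Hn\res R$ for a rectifiable set $R$ and a function $\theta$ with values in the positive integers.
\end{mthm}

\begin{remark}
In particular a smooth mean curvature flow with bounded area cannot emerge from an unrectifiable measure, from Lebesgue measure, or from a surface of non-integer multiplicity. No bounds on density ratios or curvature are assumed.
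\end{remark}

For $k=1$ we can treat sets of any size. The \emph{Lipschitz harmonic capacity} of a compact set $E\subset\R^{n+1}$ is $\kappa(E):=\sup|\langle\Delta f,1\rangle|$, where $f$ ranges over the $1$-Lipschitz functions on $\R^{n+1}$ which are harmonic outside $E$.

\begin{mthm}
\label{main3}
There is a constant $C=C(n)$ such that every compact set $K\subset\R^{n+1}$ satisfies
\begin{align*}
T(K)\leq C\,\kappa(K)^{2/n}.
\end{align*}
If $K'\subset K$ is compact and $\kappa(E)=0$ for every compact $E\subset K\setminus K'$, then $F_t(K)=F_t(K')$ for all $t>0$. A quantitative version is given in Theorem \ref{capthm}.
\end{mthm}

\begin{remark}
\begin{enumerate}
\item Since $\kappa\leq C\Hn$, this strengthens \eqref{esbound}.
\item A compact set is removable for Lipschitz harmonic functions exactly if its capacity vanishes. So all these sets are removable for the flow. The converse fails, as a closed hemisphere shows.
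\end{enumerate}
\end{remark}

\paragraph{Outline of the proof of Theorem \ref{main1}}
Let $x_0\in F_{t_0}(K)$. The minimum principle and the Hahn--Banach theorem give a probability measure $\omega$ on $K$, which plays the role of the heat kernel of the flow based at $(t_0,x_0)$. It comes with a linear identity for test functions, into which we insert Huisken's kernel. This expresses the Gaussian density ratio of $\omega$ at a point $y$ and scale $\sqrt{\sigma}$ through an integral over space-time. The ratio need not be monotone in $\sigma$, but we show that the integral converges as $\sigma\searrow 0$. Hence $\omega$ has an $n$-dimensional density at every point. By Preiss' theorem $\omega$ then gives no mass to $K\setminus K'$. As its second moment about $x_0$ is $2nt_0$, the point $x_0$ lies within distance $\sqrt{2nt_0}$ of $K'$. Restarting the flow at small times finishes the proof.

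\paragraph{Outline of the proof of Theorem \ref{main2}}
Brakke's inequality yields the same linear identity for $\mu$, with an additional defect measure. The density argument still works at $\Hn$-almost every point of a set of $\sigma$-finite measure. The clearing out lemma shows that $\mu$ is carried by such a set. Integrality follows by blowing up at a typical point, where the defect is negligible.

\paragraph{Outline of the proof of Theorem \ref{main3}}
The error term in the identity for Huisken's kernel measures the distance of the pole from the tangent planes of the flow. We integrate it over the pole with respect to $\omega$. This bounds a square function of Jones' $\beta$-numbers of $\omega$. Known results on singular integrals turn that bound into a lower bound for the capacity.

\paragraph{Organisation of the paper}
Section \ref{notation} collects notation and standard facts. The measure $\omega$ is constructed in section \ref{represent}, and densities are studied in section \ref{densities}. Theorems \ref{main1} and \ref{main2} follow in sections \ref{removable} and \ref{brakkesec}. Section \ref{squarefct} contains the square function estimate, from which Theorem \ref{main3} is derived in section \ref{capacity}. Two auxiliary lemmas are proved in the appendix.

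\subsection{Notation and definitions}
\label{notation}

The letters $C$ and $c$ stand for positive constants which depend only on $n$ and $k$ and may vary from line to line. The open ball in $\RN$ is $\B(y,r)$, and
\begin{align*}
\Q(y,r):=(0,r^2)\times\B(y,r).
\end{align*}
For $S\in\Gr$ we write $S^{\bot}:=\mathrm{id}-S$. A function $\phi=\phi(t,z)$ gives rise to the function
\begin{align*}
\Lop\phi(t,z,S):=\partial_t\phi(t,z)-S\cdot D^2\phi(t,z).
\end{align*}
Huisken's kernel \cite{huisken}, with time reversed, is $\Phi(t,z):=(4\pi t)^{-n/2}e^{-|z|^2/(4t)}$ for $t>0$. Differentiation shows
\begin{align}
\label{kernel}
\Lop\Phi(t,z,S)=\frac{|S^{\bot}z|^2}{4t^2}\,\Phi(t,z)\geq 0,
\qquad
\Lop\left(|z|^2+2nt\right)=0.
\end{align}
Outside any neighbourhood of $(0,0)$ both $\Phi$ and $D\Phi$ are bounded.

\paragraph{Densities}
Measures are non-negative Borel measures. Let $\alpha_n$ be the volume of the unit ball in $\R^n$. We write $\Theta^{*}(\mu,y)$ for the upper limit of $\mu(\B(y,r))/(\alpha_nr^n)$ as $r\searrow 0$, and $\Theta(\mu,y)$ for the limit if it exists. We use the following facts about a finite measure $\mu$ and a Borel set $E$.
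\begin{itemize}
\item[(D1)] Let $\lambda\in(0,\infty)$. If $\Theta^*(\mu,\cdot)\leq\lambda$ on $E$, then $\mu(E)\leq 2^n\lambda\Hn(E)$. If $\Theta^*(\mu,\cdot)\geq\lambda$ on $E$, then $\mu(E)\geq\lambda\Hn(E)$. See \cite[6.9]{mattila}.
\item[(D2)] If $\Hn(E)<\infty$, then $\Theta^*(\Hn\res E,\cdot)\leq 1$ almost everywhere on $E$, see \cite[6.2]{mattila}. If $E$ is rectifiable and $\mu=\theta\,\Hn\res E$, then at $\Hn$-almost every $y\in E$ we have $\Theta(\mu,y)=\theta(y)$, and the measures $r^{-n}\mu(y+r\,\cdot\,)$ converge to $\theta(y)\Hn\res P$ for some $P\in\Gr$. See \cite[ch.~16]{mattila}.
\item[(D3)] (Preiss \cite{preiss}) If $\Theta(\mu,y)$ exists and lies in $(0,\infty)$ for $\mu$-almost every $y$, then $\mu$ is carried by a rectifiable set.
\item[(D4)] If $\int\Phi(\sigma,w-y)\,d\mu(w)\to\theta\in[0,\infty)$ as $\sigma\searrow 0$, then $\Theta(\mu,y)=\theta$. This is Karamata's Tauberian theorem \cite[1.7.1$'$]{bgt} for the image of $\mu$ under $w\mapsto|w-y|^2$.
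\end{itemize}

\paragraph{Level set flow}
Solutions of \eqref{lsf} are always uniformly continuous viscosity solutions. From \cite[\S 2]{as96} we need three properties.
\begin{itemize}
\item[(L1)] Every uniformly continuous initial function has a unique solution. Ordered initial functions have ordered solutions.
\item[(L2)] If $u$ is a solution and $f:\R\to\R$ is Lipschitz and non-decreasing, then $f\circ u$ is a solution.
\item[(L3)] If $u$ is a solution, $\psi$ is smooth and $u+\psi$ has a local minimum at $(t,x)$ with $t>0$, then $\Lop\psi(t,x,S)\leq 0$ for some $S\in\Gr$.
\end{itemize}
The last one is immediate from the definition of a supersolution. Affine functions are stationary solutions. Hence for $K\subset\overline{\B(0,R)}$ the solution with initial value $\dist(\cdot,K)$ satisfies
\begin{align}
\label{proper}
u(t,x)\geq\max\{|x|-R,0\}.
\end{align}
In particular the track $Z_{t_0}:=\{(t,x):\;0\leq t\leq t_0,\;x\in F_t(K)\}$ is compact.

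\section{General co-dimension}

\subsection{Representing measures}
\label{represent}

Level set flows and Brakke flows will both be studied through the following linear notion.

\begin{defn}
\label{mflowdef}
Let $U\subset\RN$ be open and $\tau\in(0,\infty)$. Consider finite measures $\mu$ on $U$, $V$ on $(0,\tau)\times U\times\Gr$ and $m$ on $(0,\tau)\times U$. We call $(\mu,V,m)$ a \emph{measure flow} if there is a $\Lambda<\infty$ with
\begin{align}
\label{mflowa}
V\left((0,s)\times U\times\Gr\right)\leq\Lambda s\qquad\text{for all }s>0,
\end{align}
and if all $\phi\in\mathcal{C}^{\infty}_c([0,\tau)\times U)$ satisfy
\begin{align}
\label{mflowb}
\int\phi(0,\cdot)\,d\mu+\int\Lop\phi\,dV=\int\phi\,dm.
\end{align}
We refer to $\mu$ as the \emph{initial measure} and to $m$ as the \emph{defect}.
\end{defn}

The next proposition is an analytic form of the stochastic representation of the level set flow, which is due to Buckdahn, Cardaliaguet and Quincampoix \cite{bcq} and Soner and Touzi \cite{st}. We prove it by the duality argument familiar from Jensen measures, compare Duval and Sibony \cite{ds}.

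\begin{prop}
\label{repprop}
Let $K\subset\RN$ be compact, $t_0>0$ and $x_0\in F_{t_0}(K)$. There are a probability measure $\omega$ on $K$ and a finite measure $V$ on $Z_{t_0}\times\Gr$ such that
\begin{align}
\label{rep}
\int\phi(0,\cdot)\,d\omega+\int\Lop\phi\,dV=\phi(t_0,x_0)
\end{align}
for all $\phi$ which are smooth near $Z_{t_0}$. Moreover $dV=dV_t\,dt$, with probability measures $V_t$ on $\RN\times\Gr$ for $t\in(0,t_0)$. In particular $(\omega,V,0)$ is a measure flow with $U=\RN$ and $\tau=t_0$.
\end{prop}

We call any such $\omega$ a \emph{representing measure} for $(t_0,x_0)$.

\begin{proof}
Let $X$ be the disjoint union of the compact spaces $K$ and $Z_{t_0}\times\Gr$. For $\phi\in\mathcal{C}^{\infty}(\R\times\RN)$ let $J\phi\in\mathcal{C}(X)$ be equal to $\phi(0,\cdot)$ on $K$ and to $\Lop\phi$ on $Z_{t_0}\times\Gr$. Note that $J(1+t)\equiv 1$. The minimum principle, Lemma \ref{minlem}, applied to $(1+t)\sup|J\phi|\pm\phi$ gives
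\begin{align*}
|\phi(t_0,x_0)|\leq(1+t_0)\sup|J\phi|.
\end{align*}
So $\ell(J\phi):=\phi(t_0,x_0)$ is a well defined linear functional on the range of $J$, and $\|\ell\|=1+t_0=\ell(1)$. Extend $\ell$ to $\mathcal{C}(X)$ without increasing its norm. Since $\|\ell\|=\ell(1)$, the extension is positive. The two parts of the corresponding measure on $X$ are $\omega$ and $V$. A cut-off shows that $\phi$ only needs to be smooth near $Z_{t_0}$.

The choice $\phi\equiv 1$ gives $\omega(K)=1$. The choice $\phi(t,z)=\int_0^t\chi$ gives $\int\chi(t)\,dV=\int_0^{t_0}\chi$ for every smooth $\chi$. Thus the time marginal of $V$ is Lebesgue measure on $(0,t_0)$, and disintegration provides the $V_t$.
\end{proof}

\begin{cor}
\label{repcor}
In the setting of Proposition \ref{repprop} we have
\begin{align}
\label{moment}
\int|w-x_0|^2\,d\omega(w)=2nt_0.
\end{align}
For almost every $t\in(0,t_0)$ the inequalities
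\begin{align}
\label{sandwich}
\int\Phi(\sigma,w-y)\,d\omega(w)
\leq\int\Phi(t+\sigma,z-y)\,dV_t(z,S)
\leq\Phi(t_0+\sigma,x_0-y)
\end{align}
hold for all $y\in\RN$ and $\sigma>0$. Furthermore all $y\in\RN$ and $r>0$ satisfy
\begin{gather}
\label{growth}
\omega(\B(y,r))\leq Ct_0^{-n/2}r^n,
\\
\label{deficit}
\int\frac{|S^{\bot}(z-y)|^2}{4t^2}\,\Phi(t,z-y)\,dV(t,z,S)\leq\Phi(t_0,x_0-y).
\end{gather}
\end{cor}

\begin{proof}
For \eqref{moment} insert $|z-x_0|^2+2nt$ into \eqref{rep}. Now put $\phi(t,z):=\Phi(t+\sigma,z-y)$, so that $\Lop\phi\geq 0$ by \eqref{kernel}. Let $\chi\in\mathcal{C}^{\infty}_c((0,t_0))$ be non-negative with integral one, and let $\eta(t):=\int_0^t\chi$. Inserting $(1-\eta)\phi$ and $\eta\phi$ into \eqref{rep} we find
\begin{align*}
\int\phi(0,\cdot)\,d\omega\leq\int_0^{t_0}\chi(t)\int\phi(t,\cdot)\,dV_t\,dt\leq\phi(t_0,x_0).
\end{align*}
This gives \eqref{sandwich} for almost every $t$. All three terms in \eqref{sandwich} are continuous in $(y,\sigma)$, so the exceptional set of times can be chosen independently of $(y,\sigma)$. Taking $\sigma=r^2$ gives \eqref{growth}. Finally \eqref{rep} shows $\int\Lop\phi\,dV\leq\phi(t_0,x_0)$, and \eqref{deficit} follows from Fatou's lemma as $\sigma\searrow 0$.
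\end{proof}

\subsection{Densities of the initial measure}
\label{densities}

This section is devoted to the following structure theorem, on which Theorems \ref{main1} and \ref{main2} rest.

\begin{thm}
\label{structthm}
Let $(\mu,V,m)$ be a measure flow and let $E\subset U$ be a Borel set of $\sigma$-finite $\Hn$-measure. Then $\Theta(\mu,y)$ exists and is finite for $\Hn$-almost every $y\in E$, and
\begin{align*}
\mu\res E=\Theta(\mu,\cdot)\,\Hn\res E^{\rect}.
\end{align*}
In particular $\mu(E)=0$ if $E$ is purely unrectifiable.
\end{thm}

We begin with null sets.

\begin{lem}
\label{nulllem}
If $(\mu,V,m)$ is a measure flow and $E\subset U$ is a Borel set with $\Hn(E)=0$, then $\mu(E)=0$.
\end{lem}

\begin{proof}
By inner regularity it is enough to treat compact $E$. Fix $\zeta\in\mathcal{C}^{\infty}_c([0,\tau)\times U)$ with values in $[0,1]$ and with $\zeta=1$ near $\{0\}\times E$. Given $\epsilon>0$, cover $E$ by finitely many balls $\B(y_i,r_i)$ with $y_i\in E$ and $\sum r_i^n\leq\epsilon$. The function
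\begin{align*}
\psi(t,z):=\sum_i r_i^n\,\Phi(t+r_i^2,z-y_i)
\end{align*}
satisfies $\psi(0,\cdot)\geq c$ on $E$ and $\psi\leq\epsilon t^{-n/2}$. By \eqref{kernel} we also have
\begin{align*}
\Lop(1-e^{-\psi})=e^{-\psi}\left(\Lop\psi+|S\,D\psi|^2\right)\geq 0.
\end{align*}
The derivatives of $\zeta$ are supported away from $\{0\}\times E$. On their support $\psi+|D\psi|$ is therefore at most a fixed multiple of $\epsilon$. Hence $\phi:=\zeta(1-e^{-\psi})$ satisfies $\Lop\phi\geq-A\epsilon$, with $A$ independent of $\epsilon$. Now \eqref{mflowb} gives
\begin{align*}
(1-e^{-c})\,\mu(E)\leq\int\min\{1,\epsilon t^{-n/2}\}\,dm+A\Lambda\tau\epsilon.
\end{align*}
The finite measure $m$ lives on $\{t>0\}$, so the right hand side tends to zero with $\epsilon$.
\end{proof}

The central step is the existence of the density.

\begin{prop}
\label{densprop}
Let $(\mu,V,m)$ be a measure flow and let $y\in U$ satisfy
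\begin{align}
\label{goodpoint}
\int\Phi(t,z-y)\,dm(t,z)<\infty,
\qquad
\lim_{r\searrow 0}r^{-n}m(\Q(y,r))=0.
\end{align}
Then $\int\Phi(\sigma,w-y)\,d\mu(w)$ has a finite limit as $\sigma\searrow 0$, and this limit equals $\Theta(\mu,y)$.
\end{prop}

\begin{rem}
\label{densrem}
For a representing measure the defect is zero, so \eqref{goodpoint} holds at every point. In view of \eqref{sandwich} we obtain $\Theta(\omega,y)\leq\Phi(t_0,x_0-y)$ for all $y\in\RN$.
\end{rem}

\begin{proof}[Proof of Proposition \ref{densprop}]
After a translation $y=0$. Choose $\rho\in(0,1)$ and $\zeta\in\mathcal{C}^{\infty}_c([0,\tau)\times U)$ with values in $[0,1]$ such that $\zeta=1$ on $\overline{\Q(0,\rho)}$. In this proof $A$ denotes finite constants which may depend on the flow, on $\rho$ and on $\zeta$, but not on the parameters $\sigma,\delta,r,s$ below.

For $\sigma\in[0,1]$ write $\Phi_{\sigma}(t,z):=\Phi(t+\sigma,z)$. Then
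\begin{align*}
\Lop(\zeta\Phi_{\sigma})=\zeta\Lop\Phi_{\sigma}+e_{\sigma},
\qquad
e_{\sigma}:=\Phi_{\sigma}\Lop\zeta-2\,(S\,D\zeta)\cdot D\Phi_{\sigma}.
\end{align*}
The functions $e_{\sigma}$ vanish on $\Q(0,\rho)$. Hence $|e_{\sigma}|\leq A$, and $\int e_{\sigma}\,dV\to\int e_0\,dV$ as $\sigma\searrow 0$. For $\sigma>0$, equation \eqref{mflowb} reads
\begin{align}
\label{dens1}
\int(\zeta\Phi_{\sigma})(0,\cdot)\,d\mu
=\int\zeta\Phi_{\sigma}\,dm-\int\zeta\Lop\Phi_{\sigma}\,dV-\int e_{\sigma}\,dV.
\end{align}
We have to show that the first two integrals on the right converge.

\emph{Step 1: Splitting space-time.}
For $\sigma,\delta\in(0,1]$ consider the thin region
\begin{align*}
W=W(\sigma,\delta):=\left\{(t,z):\;0<t<\delta\sqrt{\sigma}\,|z|\right\}.
\end{align*}
Any fixed point with $t>0$ lies outside $W$ once $\sigma$ is small. At points outside $W$ with $t>0$ we have
\begin{align*}
\frac{|z|^2}{4t}-\frac{|z|^2}{4(t+\sigma)}\leq\frac{\sigma|z|^2}{4t^2}\leq\frac{1}{4\delta^2}.
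\end{align*}
Together with \eqref{kernel} this yields
\begin{align}
\label{dens2}
\Phi_{\sigma}\leq e^{1/(4\delta^2)}\,\Phi_0,
\qquad
\Lop\Phi_{\sigma}\leq e^{1/(4\delta^2)}\,\Lop\Phi_0
\qquad\text{outside }W.
\end{align}
Next let $r_j:=2^j\sqrt{\sigma}$. Divide $W$ into $W_0:=W\cap\{|z|<r_0\}$ and $W_j:=W\cap\{r_{j-1}\leq|z|<r_j\}$ for $j\geq 1$. On $W_j$ we have $t<\delta2^j\sigma$, so
\begin{align}
\label{dens3}
W_j\subset(0,\delta r_j^2)\times\B(0,r_j).
\end{align}
For $j\geq 1$ we also get $t+\sigma\leq 2^{j+1}\sigma$, and thus $|z|^2/(4(t+\sigma))\geq 2^{j-5}$ on $W_j$. Consequently, for all $j\geq 0$,
\begin{align}
\label{dens4}
\Phi_{\sigma}\leq a_jr_j^{-n},
\qquad
\Lop\Phi_{\sigma}\leq a_jr_j^{-n-2}
\qquad\text{on }W_j,
\end{align}
where $a_j:=2^{1+j(n+4)}\exp(-2^{j-5})$. This sequence is summable.

\emph{Step 2: The defect.}
Take $\delta=1$. By \eqref{dens3} and \eqref{dens4},
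\begin{align*}
\int_W\Phi_{\sigma}\,dm\leq\sum_{j\geq 0}a_j\,r_j^{-n}m(\Q(0,r_j)).
\end{align*}
The function $r\mapsto r^{-n}m(\Q(0,r))$ is bounded on $(0,\infty)$ and tends to zero with $r$. So the sum tends to zero as $\sigma\searrow 0$. Outside $W$ dominated convergence applies, by \eqref{dens2} and \eqref{goodpoint}. We conclude
\begin{align}
\label{dens5}
\lim_{\sigma\searrow 0}\int\zeta\Phi_{\sigma}\,dm=\int\zeta\Phi_0\,dm<\infty.
\end{align}
In particular $\int\zeta\Phi_{\sigma}\,dm\leq A$ for all $\sigma\in(0,1]$. The left hand side of \eqref{dens1} is non-negative, so Fatou's lemma shows
\begin{align}
\label{dens6}
\int\zeta\Lop\Phi_0\,dV<\infty.
\end{align}

\emph{Step 3: The mass of flat cylinders.}
We claim that
\begin{align}
\label{dens7}
V\left((0,s)\times\B(0,r)\times\Gr\right)\leq A\,s\,r^n
\qquad\text{whenever }0<s\leq r^2.
\end{align}
For $r>\rho$ this follows from \eqref{mflowa}. For $r\leq\rho$ choose a smooth non-decreasing $\eta:[0,\infty)\to[0,1]$ with $\eta(t)=t/(2s)$ on $[0,s]$. Insert $\eta\zeta\Phi_{r^2}$ into \eqref{mflowb}. As $\eta(0)=0$ and $\Lop\Phi_{r^2}\geq 0$, we get
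\begin{align*}
\int\eta'\zeta\Phi_{r^2}\,dV\leq\int\zeta\Phi_{r^2}\,dm+\int|e_{r^2}|\,dV\leq A.
\end{align*}
On $(0,s)\times\B(0,r)$ the integrand on the left is at least $c\,s^{-1}r^{-n}$. This proves \eqref{dens7}.

\emph{Step 4: Conclusion.}
Fix $\delta\in(0,1]$. From \eqref{dens3}, \eqref{dens4} and \eqref{dens7} we obtain
\begin{align*}
\int_{W\times\Gr}\zeta\Lop\Phi_{\sigma}\,dV
\leq\sum_{j\geq 0}a_jr_j^{-n-2}\cdot A\,\delta r_j^{2}\,r_j^{n}\leq A\delta.
\end{align*}
By \eqref{dens2}, \eqref{dens6} and dominated convergence, the integral over the complement of $W\times\Gr$ tends to $\int\zeta\Lop\Phi_0\,dV$. Since $\delta$ is arbitrary,
\begin{align*}
\lim_{\sigma\searrow 0}\int\zeta\Lop\Phi_{\sigma}\,dV=\int\zeta\Lop\Phi_0\,dV.
\end{align*}
Together with \eqref{dens5} this shows that the left hand side of \eqref{dens1} has a finite limit. The cut-off does not change the limit, because $\Phi(\sigma,\cdot)\to 0$ uniformly outside $\B(0,\rho)$. By (D4) the limit is $\Theta(\mu,0)$.
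\end{proof}

Preiss' theorem has been combined with Gaussian densities before, at almost every time, in \cite{bos}. Proposition \ref{densprop} makes it available at the initial time.

\begin{proof}[Proof of Theorem \ref{structthm}]
Splitting $E$ into countably many pieces, we can assume $\Hn(E)<\infty$. By Lemma \ref{goodlem}, condition \eqref{goodpoint} holds at $\Hn$-almost every $y\in E$. At these points $\Theta(\mu,y)$ exists and is finite, by Proposition \ref{densprop}.

The second part of (D1), applied to $\mu\res(U\setminus E)$, shows that this measure has density zero $\Hn$-almost everywhere on $E$. Hence
\begin{align}
\label{struct1}
\Theta(\mu\res E,y)=\Theta(\mu,y)<\infty
\end{align}
for $\Hn$-almost every $y\in E$. By Lemma \ref{nulllem} this also holds for $\mu$-almost every $y\in E$. By the first part of (D1), the points of $E$ at which the density vanishes form a $\mu$-null set. So (D3) applies, and $\mu\res E$ is carried by a rectifiable set.

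That set meets $E\setminus E^{\rect}$ in an $\Hn$-null set. Lemma \ref{nulllem} and the Radon--Nikodym theorem now give $\mu\res E=\theta\,\Hn\res E^{\rect}$ for some function $\theta$. By (D2) and \eqref{struct1}, $\theta=\Theta(\mu,\cdot)$ almost everywhere on $E^{\rect}$.
\end{proof}

\subsection{Removable sets}
\label{removable}

We now prove Theorem \ref{main1}. Its pointwise version is a clearing out statement in which only the rectifiable part is counted.

\begin{thm}
\label{clearthm}
Let $K'\subset K\subset\RN$ be compact. Suppose that $K\setminus K'$ has $\sigma$-finite $\Hn$-measure and put $R:=(K\setminus K')^{\rect}$. Then all $t_0>0$ and $x_0\in F_{t_0}(K)\setminus K'$ satisfy
\begin{align}
\label{cleara}
\frac{2nt_0}{\dist(x_0,K')^2}+\int_R\Phi(t_0,x_0-y)\,d\Hn(y)\geq 1.
\end{align}
If $K'=\emptyset$, then the first term is to be read as zero, and in addition
\begin{align}
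\label{clearb}
\Hn(R)\geq(4\pi e\,t_0)^{n/2}.
\end{align}
\end{thm}

\begin{proof}
Let $\omega$ be a representing measure for $(t_0,x_0)$. Theorem \ref{structthm} and Remark \ref{densrem} give the inequality of measures
\begin{align}
\label{clear1}
\omega\res(K\setminus K')\leq\Phi(t_0,x_0-\cdot\,)\,\Hn\res R.
\end{align}
By \eqref{moment} we have $\omega(K')\leq 2nt_0\dist(x_0,K')^{-2}$. Since $\omega(K)=1$, this proves \eqref{cleara}. For $K'=\emptyset$ we combine \eqref{clear1}, Jensen's inequality and \eqref{moment} to get
\begin{align*}
\Hn(R)\geq(4\pi t_0)^{n/2}\int\exp\left(\frac{|y-x_0|^2}{4t_0}\right)d\omega(y)\geq(4\pi t_0)^{n/2}e^{n/2}.
\end{align*}
This is \eqref{clearb}.
\end{proof}

The next lemma turns information on representing measures into removability.

\begin{lem}
\label{removelem}
Let $K'\subset K$ be compact. Suppose that for all $t_0>0$ and $x_0\in F_{t_0}(K)$ some representing measure for $(t_0,x_0)$ is carried by $K'$. Then $F_t(K)=F_t(K')$ for all $t>0$.
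\end{lem}

\begin{proof}
The empty set carries no probability measure, so the case $K'=\emptyset$ is clear. Otherwise let $u$ and $u'$ be the solutions of \eqref{lsf} with initial values $\dist(\cdot,K)$ and $d':=\dist(\cdot,K')$. By (L1) we have $0\leq u\leq u'$, hence $F_t(K')\subset F_t(K)$.

For the other inclusion let $x\in F_t(K)$, $s\in(0,t)$ and $\epsilon:=2\sqrt{2ns}$. The hypothesis and \eqref{moment} show $d'\leq\epsilon/2$ on $F_s(K)$. So $u(s,\cdot)$ is positive on the closed set $\{d'\geq\epsilon\}$. By \eqref{proper} its infimum $a$ over that set is positive too. The function
\begin{align*}
f(v):=\min\left\{\max\{v-\epsilon,0\},a\right\}
\end{align*}
therefore satisfies $f\circ d'\leq u(s,\cdot)$. Properties (L1) and (L2) yield
\begin{align*}
f(u'(t-s,x))\leq u(t,x)=0,
\end{align*}
that is, $u'(t-s,x)\leq 2\sqrt{2ns}$. Letting $s\searrow 0$ we obtain $x\in F_t(K')$.
\end{proof}

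\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that $K\setminus K'$ is purely unrectifiable and of $\sigma$-finite measure. By Theorem \ref{structthm} it is a null set for every representing measure, so Lemma \ref{removelem} applies. The bound \eqref{main1b} follows from \eqref{clearb}.
\end{proof}

For $n=1$ a purely unrectifiable compact set of finite length is totally disconnected, which already forces it to disappear. There is no such reason in higher dimensions.

\begin{exmp}
\label{sponge}
Let $n=2$ and $k=1$. Let $\Gamma\subset[0,1]$ be the Cantor set obtained by repeatedly deleting middle halves. Let $K$ consist of the points of $[0,1]^3$ which have at least two coordinates in $\Gamma$. This sponge is compact. It is path connected, as each of its points is joined to the origin by at most three segments parallel to the axes.

The set $K$ is the union of three copies of $\Gamma\times\Gamma\times[0,1]$, so $0<\mathscr{H}^2(K)<\infty$. Its projections to all three coordinate planes have zero area. By the area formula $K$ is purely unrectifiable. Theorem \ref{main1} gives $F_t(K\cup K')=F_t(K')$ for every compact $K'\subset\R^3$ and every $t>0$.
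\end{exmp}

\subsection{Initial values of Brakke flows}
\label{brakkesec}

A family of Radon measures $(\mu_t)_{t\in(0,\tau)}$ on $U$ is an \emph{integral Brakke flow} if it has the following properties. For almost every $t$ the measure $\mu_t$ is the weight of an integral $n$-varifold with tangent planes $S_t(z)$ and generalised mean curvature vector $\mathbf{H}$. The function $1+|\mathbf{H}|^2$ is locally integrable with respect to $d\mu_t\,dt$. For $0<t_1<t_2<\tau$ and non-negative $\phi\in\mathcal{C}^1_c([t_1,t_2]\times U)$,
\begin{align*}
\int\phi(t_2,\cdot)\,d\mu_{t_2}-\int\phi(t_1,\cdot)\,d\mu_{t_1}
\leq\int_{t_1}^{t_2}\!\!\int\left(\partial_t\phi+D\phi\cdot\mathbf{H}-|\mathbf{H}|^2\phi\right)d\mu_t\,dt.
\end{align*}
If $\phi$ is of class $\mathcal{C}^2$, the definition of $\mathbf{H}$ turns this into
\begin{align}
\label{brakke}
\int\phi(t_2,\cdot)\,d\mu_{t_2}-\int\phi(t_1,\cdot)\,d\mu_{t_1}
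\leq\int_{t_1}^{t_2}\!\!\int\Lop\phi(t,z,S_t(z))\,d\mu_t(z)\,dt.
\end{align}
We rely on three classical results.
\begin{itemize}
\item[(B1)] (Clearing out, \cite[6.3]{brakke}, \cite[12.2]{ilmanen}) There are $\epsilon_0,c_0\in(0,1)$, depending only on $n$ and $k$, with this property. If $\overline{\B(z,r)}\subset U$, $0<s<s+c_0r^2<\tau$ and $\mu_s(\B(z,r))\leq\epsilon_0r^n$, then $z\notin\spt\mu_{s+c_0r^2}$.
\item[(B2)] (Perpendicularity, \cite[5.8]{brakke}) We have $S_t\mathbf{H}=0$ almost everywhere.
\item[(B3)] (Compactness, \cite[7.1]{ilmanen}) A sequence of integral Brakke flows with locally uniformly bounded mass has a subsequence whose measures converge, at every time, to those of an integral Brakke flow.
\end{itemize}
Throughout this section $\eta:[0,\infty)\to[0,1]$ is a fixed smooth function with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$.

\begin{lem}
\label{brakkelem}
In the setting of Theorem \ref{main2} let $U'$ be an open set with compact closure in $U$. Let $V$ be the image of $d\mu_t\,dt$ under $(t,z)\mapsto(t,z,S_t(z))$. Then there are $\tau'\in(0,\tau)$ and a measure $m$ such that $(\mu,V,m)$, restricted to $U'$ and to times below $\tau'$, is a measure flow.
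\end{lem}

\begin{proof}
As $\mu_t\to\mu$, the masses of any compact subset of $U$ stay bounded for small $t$. This gives \eqref{mflowa} on $U'$ for a suitable $\tau'$. It also shows that
\begin{align*}
\ell(\phi):=\int\phi(0,\cdot)\,d\mu+\int\Lop\phi\,dV
\end{align*}
is well defined for $\phi\in\mathcal{C}^{\infty}_c([0,\tau)\times U)$. Letting $t_1\searrow 0$ and $t_2\nearrow\tau$ in \eqref{brakke}, we see that $\ell(\phi)\geq 0$ whenever $\phi\geq 0$. So $\ell$ is given by a Radon measure $m$ on $[0,\tau)\times U$, which is finite on $[0,\tau')\times U'$.

It remains to check that $m$ has no mass at $t=0$. For $\zeta\in\mathcal{C}^{\infty}_c(U)$,
\begin{align*}
\int\eta(t/\epsilon)\zeta(z)\,dm
=\int\zeta\,d\mu+\int_0^2\eta'(s)\int\zeta\,d\mu_{\epsilon s}\,ds+O(\epsilon).
\end{align*}
The right hand side tends to zero with $\epsilon$, because $\mu_t\to\mu$.
\end{proof}

\begin{lem}
\label{poslem}
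In the setting of Theorem \ref{main2} we have $\Theta^*(\mu,y)>0$ for $\mu$-almost every $y$.
\end{lem}

\begin{proof}
We work with the measure flow from Lemma \ref{brakkelem}. By Egorov's theorem it is enough to prove $\mu(E)=0$ for every compact $E\subset U'$ with
\begin{align}
\label{pos1}
\lim_{r\searrow 0}\;\sup_{y\in E}\,r^{-n}\mu(\B(y,r))=0.
\end{align}
Fix $L\geq 1$. We claim that all sufficiently small $t>0$ satisfy
\begin{align}
\label{pos2}
\spt\mu_t\cap\{z:\;\dist(z,E)\leq L\sqrt{t}\}=\emptyset.
\end{align}
Put $r:=\sqrt{t/c_0}$ and let $\dist(z,E)\leq L\sqrt{t}$. Then $\overline{\B(z,r)}\subset\B(y,(L+2)r)$ for some $y\in E$. If $t$ is small, independently of $z$, this ball lies in $U'$ and \eqref{pos1} gives $\mu(\overline{\B(z,r)})<2^{-n}\epsilon_0r^n$. The same strict inequality holds for $\mu_s$ when $s$ is close to zero. For such $s$ we can also arrange that $r_s:=\sqrt{(t-s)/c_0}$ exceeds $r/2$. Then $\mu_s(\B(z,r_s))\leq\epsilon_0r_s^n$, and (B1) gives $z\notin\spt\mu_t$. This proves \eqref{pos2}.

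For small $\rho>0$ choose a smooth function $\chi$ with values in $[0,1]$ such that
\begin{align*}
\chi=1\text{ on }E,
\qquad
\spt\chi\subset\{\dist(\cdot,E)\leq L\rho\},
\qquad
|D^2\chi|\leq C(L\rho)^{-2}.
\end{align*}
Insert $\phi(t,z):=\eta(t/\rho^2)\chi(z)$ into \eqref{mflowb}. The function $\partial_t\phi$ is supported where $\rho^2\leq t\leq 2\rho^2$ and $\dist(z,E)\leq L\sqrt{t}$. By \eqref{pos2} this set is $V$-null. Using \eqref{mflowa} we arrive at
\begin{align*}
\mu(E)\leq m\left((0,2\rho^2)\times U'\right)+C\Lambda L^{-2}.
\end{align*}
Now let $\rho\searrow 0$ and afterwards $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The statement is local, so we again work with the measure flow from Lemma \ref{brakkelem}. By Lemma \ref{poslem} the measure $\mu$ is carried by $\{\Theta^*(\mu,\cdot)>0\}$. This set has $\sigma$-finite $\Hn$-measure by (D1). Theorem \ref{structthm} therefore gives $\mu=\theta\,\Hn\res R$, with $R$ rectifiable and $\theta>0$.

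It remains to show that $\theta$ is an integer. Define
\begin{align*}
\mu^r:=r^{-n}\mu(y+r\,\cdot\,),
\qquad
\mu^r_t:=r^{-n}\mu_{r^2t}(y+r\,\cdot\,).
\end{align*}
By (D2) and Lemma \ref{goodlem}, almost every $y\in R$ satisfies \eqref{goodpoint} and $\mu^r\to\theta(y)\Hn\res P$ for some $P\in\Gr$. Fix such a point.

Brakke's barrier $\varphi(t,z):=\max\{\varrho^2-|z-z_0|^2-2nt,0\}^3$ satisfies $\Lop\varphi\leq 0$. For given $z_0$, $\varrho$ and all small $r$, inequality \eqref{brakke} thus implies
\begin{align}
\label{int1}
\int\varphi(t,\cdot)\,d\mu^r_t\leq\int\varphi(0,\cdot)\,d\mu^r.
\end{align}
Hence the masses of the $\mu^r_t$ are uniformly bounded on bounded subsets of space-time. By (B3) there is a sequence $r\searrow 0$ along which $\mu^r_t\to\nu_t$, where $(\nu_t)_{t>0}$ is an integral Brakke flow in $\RN$.

For $z\notin P$ and $t>0$ there is a large ball $\B(z_0,\varrho)$ which misses $P$ and satisfies $|z-z_0|^2+2nt<\varrho^2$. So \eqref{int1} shows $\spt\nu_t\subset P$. By (B2), for almost every $t$ we have $\int\operatorname{div}_PX\,d\nu_t=0$ for all test vector fields $X$ with values in $P$. At these times $\nu_t=\theta_t\,\Hn\res P$ with a constant $\theta_t\in\{0,1,2,\ldots\}$. By \eqref{brakke} the numbers $\theta_t$ are non-increasing in $t$, and by \eqref{int1} they are bounded. Consequently $\theta_t$ equals a fixed integer $\theta_*$ for almost all small $t$.

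Let $\zeta\in\mathcal{C}^{\infty}_c(\B(0,1))$ take values in $[0,1]$ and satisfy $\zeta(0)=1$. For small $\epsilon>0$ insert
\begin{align*}
\phi(t,z):=r^{-n}\,\eta\left(\frac{t}{\epsilon r^2}\right)\zeta\left(\frac{z-y}{r}\right)
\end{align*}
into \eqref{mflowb}. With the mass bound from \eqref{int1} this gives
\begin{align*}
\left|\int\zeta\,d\mu^r+\int_0^2\eta'(s)\int\zeta\,d\mu^r_{\epsilon s}\,ds\right|
\leq r^{-n}m(\Q(y,r))+A\epsilon,
\end{align*}
where $A$ depends neither on $r$ nor on $\epsilon$. Let $r\searrow 0$ along the chosen sequence. By \eqref{goodpoint} and dominated convergence,
\begin{align*}
|\theta(y)-\theta_*|\int_P\zeta\,d\Hn\leq A\epsilon.
\end{align*}
As $\epsilon$ can be taken arbitrarily small, $\theta(y)=\theta_*$.
\end{proof}

\section{Co-dimension one}

We now take $k=1$ and make no assumption on the Hausdorff measure of the initial set. For a finite measure $\nu$ put
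\begin{gather*}
\theta_{\nu}(y,r):=\frac{\nu(\B(y,r))}{r^n},
\qquad
\beta_{\nu}(y,r)^2:=\inf_P\frac{1}{r^{n+2}}\int_{\B(y,r)}\dist(w,P)^2\,d\nu(w),
\\
\mathcal{E}(\nu):=\int\!\!\int_0^{\infty}\beta_{\nu}(y,r)^2\,\theta_{\nu}(y,r)\,\frac{dr}{r}\,d\nu(y),
\end{gather*}
where $P$ runs over all affine $n$-planes. The restriction on the co-dimension enters only through the next result. It combines the singular integral estimates of Azzam and Tolsa \cite{at} and Girela-Sarri\'on \cite{girela} with the description of $\kappa$ in \cite{volberg}. In this form it is one half of \cite[Corollary 1.5]{tolsa}.

\setcounter{thm}{0}
\begin{thm}[\cite{girela}, \cite{tolsa}]
\label{citedcap}
There is a $c=c(n)>0$ with the following property. Let $\nu$ be a finite measure on a compact set $E\subset\R^{n+1}$. If $\theta_{\nu}(y,r)\leq 1$ for all $y$ and $r$, and if $\mathcal{E}(\nu)\leq\nu(E)$, then $\kappa(E)\geq c\,\nu(E)$.
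\end{thm}

\subsection{A square function estimate}
\label{squarefct}

The idea of bounding $\beta$-numbers by averaging the error term of a monotonicity formula over its centre is taken from Naber and Valtorta \cite{nv}. Here the error term lives on the flow and the $\beta$-numbers belong to the initial measure. The link between them is \eqref{sandwich}.

\begin{prop}
\label{betaprop}
Every representing measure $\omega$ for a point $(t_0,x_0)$ satisfies $\mathcal{E}(\omega)\leq Ct_0^{-n}$.
\end{prop}

\begin{proof}
Identity \eqref{rep} and the claim are both invariant under parabolic dilation, so let $t_0=1$. Since $\beta_{\omega}(y,r)^2$ and $\theta_{\omega}(y,r)$ are at most $r^{-n}$, the radii $r\geq 1$ contribute at most $C$ to $\mathcal{E}(\omega)$.

Observe that $|S^{\bot}(z-w)|$ is the distance of $w$ from the affine plane $z+S$. Define
\begin{align*}
N(t):=\int\!\!\int\frac{\dist(w,z+S)^2}{t}\,\Phi(t,z-w)\,d\omega(w)\,dV_t(z,S).
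\end{align*}
Integrating \eqref{deficit} with respect to $\omega$ gives $\int_0^1N(t)\,\frac{dt}{t}\leq C$. So it suffices to prove
\begin{align}
\label{beta1}
\int\beta_{\omega}(y,r)^2\,\theta_{\omega}(y,r)\,d\omega(y)\leq CN(t),
\qquad r:=\sqrt{t},
\end{align}
for every $t\in(0,1)$ at which \eqref{sandwich} holds.

Let $(y_i)$ be a maximal family of points in $\spt\omega$ with mutual distances at least $r$. The balls $B_i:=\B(y_i,2r)$ have bounded overlap. Every $y\in\spt\omega$ satisfies $\B(y,r)\subset B_i$ for some $i$. With $\theta_i:=\theta_{\omega}(y_i,2r)$ and $\beta_i:=\beta_{\omega}(y_i,2r)$ we thus have
\begin{align}
\label{beta2}
\int\beta_{\omega}(y,r)^2\,\theta_{\omega}(y,r)\,d\omega(y)\leq C\sum_ir^n\beta_i^2\theta_i^2.
\end{align}

For $a>0$ put
\begin{align*}
g_i(a):=r^{-n}\int\exp\left(-a\,\frac{|z-y_i|^2}{t}\right)dV_t(z,S).
\end{align*}
The first inequality in \eqref{sandwich} with $\sigma=t/4$ gives $\theta_i\leq Cg_i(\frac15)$. The second one with $\sigma=3t/2$ gives $g_i(\frac{1}{10})\leq C$. By the Cauchy--Schwarz inequality,
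\begin{align}
\label{beta3}
\theta_i^2\leq Cg_i\left(\tfrac15\right)^2
\leq Cg_i\left(\tfrac{1}{10}\right)g_i\left(\tfrac{3}{10}\right)
\leq Cg_i\left(\tfrac{3}{10}\right).
\end{align}
For $w\in B_i$ and any $z$ we have $|z-w|^2\leq\frac65|z-y_i|^2+24t$, and hence
\begin{align*}
\Phi(t,z-w)\geq c\,r^{-n}\exp\left(-\frac{3}{10}\,\frac{|z-y_i|^2}{t}\right).
\end{align*}
By the definition of $\beta_i$, every $(z,S)$ satisfies $t^{-1}\int_{B_i}\dist(w,z+S)^2\,d\omega(w)\geq r^n\beta_i^2$. Using the bounded overlap and then \eqref{beta3} we obtain
\begin{align*}
N(t)\geq c\sum_ir^n\beta_i^2\,g_i\left(\tfrac{3}{10}\right)\geq c\sum_ir^n\beta_i^2\theta_i^2.
\end{align*}
In view of \eqref{beta2} this is \eqref{beta1}.
\end{proof}

\subsection{Extinction and capacity}
\label{capacity}

Theorem \ref{main3} is a consequence of the following bound for representing measures.

\begin{thm}
\label{capthm}
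Let $E\subset K\subset\R^{n+1}$ be compact, $t_0>0$ and $x_0\in F_{t_0}(K)$. Then every representing measure $\omega$ for $(t_0,x_0)$ satisfies
\begin{align*}
\omega(E)^{3/2}\leq C\,t_0^{-n/2}\kappa(E).
\end{align*}
\end{thm}

\begin{proof}
By \eqref{growth} and Proposition \ref{betaprop} there is a $C_1=C_1(n)$ such that $\theta_{\omega}\leq C_1t_0^{-n/2}$ and $\mathcal{E}(\omega)\leq C_1^2t_0^{-n}$. Put
\begin{align*}
a:=C_1^{-1}t_0^{n/2}\omega(E)^{1/2},
\qquad
\nu:=a\,\omega\res E.
\end{align*}
Restricting a measure increases neither $\theta$ nor $\beta$. Therefore $\theta_{\nu}\leq 1$ and
\begin{align*}
\mathcal{E}(\nu)\leq a^3\mathcal{E}(\omega)\leq a\,\omega(E)=\nu(E).
\end{align*}
Theorem \ref{citedcap} gives $\kappa(E)\geq c\,a\,\omega(E)$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
If $t_0>0$ and $F_{t_0}(K)\neq\emptyset$, then Theorem \ref{capthm} with $E=K$ gives $t_0^{n/2}\leq C\kappa(K)$. This is the bound on $T(K)$.

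Now suppose that all compact subsets of $K\setminus K'$ have capacity zero. By Theorem \ref{capthm} and inner regularity, every representing measure is carried by $K'$. Lemma \ref{removelem} finishes the proof.
\end{proof}

\appendix
\section{Appendix}

Here we supply the two elementary facts which were used above. The first is the minimum principle for smooth functions along a level set flow.

\begin{seclem}
\label{minlem}
Let $K\subset\RN$ be compact and non-empty, $t_0>0$ and $\phi\in\mathcal{C}^{\infty}(\R\times\RN)$. If $\phi(0,\cdot)\geq 0$ on $K$ and $\Lop\phi\geq 0$ on $Z_{t_0}\times\Gr$, then $\phi\geq 0$ on $Z_{t_0}$.
\end{seclem}

\begin{proof}
Suppose that $\phi$ is negative somewhere on $Z_{t_0}$. After adding $\epsilon t$ with a small $\epsilon>0$ this is still the case, and $\Lop\phi>0$ on $Z_{t_0}\times\Gr$. By compactness there is a $t_1>t_0$ such that $\Lop\phi>0$ on $Z_{t_1}\times\Gr$. Choose $\delta>0$ so small that
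\begin{align*}
\psi:=\phi+\frac{\delta}{t_1-t}
\end{align*}
takes a value $-b<0$ on $Z_{t_0}$.

Let $u$ and $R$ be as in \eqref{proper}. For each integer $j\geq 1$ let $(s_j,x_j)$ minimise $\psi+ju$ on $[0,t_1)\times\overline{\B(0,R+1)}$. The minimum is at most $-b$, and $\phi$ is bounded on this set. Hence $u(s_j,x_j)\to 0$, and $s_j$ stays away from $t_1$. A subsequence converges to a point $(s,x)\in Z_{t_1}$ with $s<t_1$ and $\psi(s,x)\leq-b$. We have $|x|\leq R$ by \eqref{proper}, and $s>0$ because $\psi(0,\cdot)>0$ on $K$.

So for large $j$ in the subsequence, $u+\psi/j$ has an interior local minimum at $(s_j,x_j)$. By (L3) there are $S_j\in\Gr$ with $\Lop\psi(s_j,x_j,S_j)\leq 0$. Passing to a limit we find $S\in\Gr$ with $\Lop\psi(s,x,S)\leq 0$. This is impossible, since $\Lop\psi\geq\Lop\phi>0$ there.
\end{proof}

The second says that a finite measure on positive times is negligible at most initial points.

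\begin{seclem}
\label{goodlem}
Let $m$ be a finite measure on $(0,\infty)\times\RN$ and let $E\subset\RN$ be a Borel set of $\sigma$-finite $\Hn$-measure. Then \eqref{goodpoint} holds for $\Hn$-almost every $y\in E$.
\end{seclem}

\begin{proof}
It is enough to consider $\Hn(E)<\infty$. By (D2) the sets
\begin{align*}
E_j:=\left\{y\in E:\;\Hn(E\cap\B(y,r))\leq jr^n\text{ for all }r>0\right\}
\end{align*}
cover almost all of $E$. Every ball satisfies $\Hn(E_j\cap\B(z,r))\leq j(2r)^n$. Summing over dyadic annuli gives $\int_{E_j}\Phi(t,z-y)\,d\Hn(y)\leq Cj$ for all $t>0$ and all $z$. Integrating with respect to $m$ shows that the first condition in \eqref{goodpoint} holds almost everywhere on $E_j$.

For the second condition let $\epsilon>0$, and let $Y$ be the set of points $y$ with $\limsup_{r\searrow 0}r^{-n}m(\Q(y,r))>\epsilon$. Given $\delta>0$, the $5r$-covering lemma provides disjoint balls $\B(y_i,r_i)$ with $r_i<\delta$ and $m(\Q(y_i,r_i))>\epsilon r_i^n$, such that the balls $\B(y_i,5r_i)$ cover $Y$. Thus
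\begin{align*}
\Hn_{10\delta}(Y)\leq C\sum_ir_i^n\leq C\epsilon^{-1}m\left((0,\delta^2)\times\RN\right).
\end{align*}
The right hand side tends to zero with $\delta$, so $\Hn(Y)=0$.
\end{proof}

\end{document}
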